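\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fh}{\mathfrak h}
\begin{document}

\title[Stable density in groups of diffeomorphisms]{Stable Density in Groups of Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on any closed connected manifold $M$, generating a dense subgroup of $\Diff^\infty_0(M)$ is an open property, and that it holds for some pairs arbitrarily close to the identity. The reason is a finite test: there are finitely many non-empty $C^5$-open sets such that every subgroup meeting all of them is $C^\infty$-dense. We deduce that the flows of an open and dense set of pairs of vector fields generate a dense subgroup, and that bunched cocycles of diffeomorphisms over a subshift of finite type of positive entropy can be approximated by cocycles whose holonomy group is H\"older-stably $C^k$-dense.
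\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $d\ge1$. Let $G=\Diff_0^\infty(M)$ be the group of its smooth diffeomorphisms isotopic to the identity, with the $C^\infty$ topology. A finite family $f_1,\dots,f_N\in G$ gives rise to the products
\[
f_{i_n}^{\pm1}\circ\dots\circ f_{i_1}^{\pm1},
\]
which are the fiber maps of a locally constant cocycle over a shift. We ask which maps can be approached by these products, and how much of the answer survives a perturbation of the family.

For matrices there are strong stability results. In a connected semisimple Lie group, generating a dense subgroup is an open condition, and some pairs satisfy it \cite{Kuranishi,BG}. Nassiri, Rajabzadeh and Reshadat \cite{NRR1,NRR2} showed that a finite open condition, the \emph{covering condition}, keeps the products of a linear cocycle bounded along a set of positive entropy. This persists under H\"older perturbations, although not under continuous ones \cite{Bochi}.

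The covering condition can be stated in any topological group. However, its use rests on compactness, and $G$ is not locally compact. Stable properties of families of diffeomorphisms have therefore been obtained on finite-dimensional spaces on which $G$ acts: the manifold itself \cite{HN}, its flag bundle \cite{BBD}, or its frame bundle \cite{FNR}. Such arguments control a product near one point and to finite order. This leaves a basic question: \emph{can a finite open condition control the whole diffeomorphism, with all its derivatives?} When inverses are allowed, the answer is yes.

\begin{maintheorem}\label{thm:A}
For every $N\ge2$, the set of tuples in $G^N$ that generate a dense subgroup of $G$ is open in the $C^5$ topology. It is non-empty, and its $C^\infty$ closure contains $(\id,\dots,\id)$.
\end{maintheorem}

The conclusion holds for every tuple of an open set, with no genericity assumption and no restriction on derivatives of order greater than five. Each such group contains an element of every non-empty open class of diffeomorphisms in $G$. It also has the same orbit closures as $G$ in every continuous action of $G$, for instance on jets of any order at any number of points. Thus one open set gives all these minimality properties at once. To our knowledge, Theorem \ref{thm:A} is new even for the circle.

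The closest earlier results concern \emph{local} approximation. Ghys \cite{Ghys} extended the Zassenhaus commutator argument to analytic diffeomorphisms close to the identity. By rescaling near a fixed point, Nakai \cite{Nakai} and Rebelo \cite{Rebelo} in dimension one, and Loray--Rebelo \cite{LR} and Belliart \cite{Belliart} in higher dimension, found local flows in the closures of analytic pseudogroups. There, the approximating maps are controlled on a small domain only. We use both ideas, commutators and rescaling, and make the convergence global.

The openness in Theorem \ref{thm:A} comes from the following statement, which takes over the role that the covering condition plays for matrices.

\begin{maintheorem}[Finite Test Principle]\label{thm:B}
There are finitely many non-empty $C^5$-open sets $\mathcal U_1,\dots,\mathcal U_q\subset G$ such that a subgroup of $G$ is dense if and only if it meets each of them.
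\end{maintheorem}

In particular, a $C^5$-dense subgroup of $G$ is $C^\infty$-dense, and every dense subgroup contains a dense subgroup with $q$ generators. By Zorn's lemma, every proper closed subgroup of $G$ lies in a maximal one.

Here is the idea. One of the test sets consists of maps $g$ with a source $p$ that is very strong compared with everything $g$ does far from $p$. Conjugation by $g$ multiplies the displacement of $p$ under a small diffeomorphism by a huge factor, while the rest of that diffeomorphism grows only mildly. After repeated conjugation it therefore looks, on all of $M$, like a small multiple of one of a $d$-dimensional family of vector fields $X_v$. A commutator squares its size but spoils its shape, and conjugation restores the shape at a smaller cost. Alternating the two operations puts the flow of some $X_v$ in the closure of the group. The fields $X_v$ are supported in a ball, even if all the generators are analytic. From compactly supported fields we reach all the others by convolution.

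For flows, density of the generated group is typical as well as stable.

\begin{maintheorem}\label{thm:C}
The set of pairs $(X,Y)$ of smooth vector fields on $M$ whose flows generate a dense subgroup of $G$ is $C^5$-open and $C^\infty$-dense. For each such pair and all sufficiently small $s,t\ne0$, the time-$s$ map of $X$ and the time-$t$ map of $Y$ generate a dense subgroup of $G$.
\end{maintheorem}

Lobry \cite{Lobry} proved that a typical pair of vector fields can steer any point to any other. By Theorem \ref{thm:C}, an open and dense set of pairs can approximately realize any element of $G$. For other controllability results in groups of diffeomorphisms, see \cite{AC,AS}.

We now return to H\"older cocycles. Let $\sigma:\Sigma\to\Sigma$ be a transitive subshift of finite type with positive entropy, with its usual metric of base $2$. For $F:\Sigma\to\Diff^s_0(M)$ write $F^n_x=F_{\sigma^{n-1}x}\circ\dots\circ F_x$ and $F_x^{-n}=(F^n_{\sigma^{-n}x})^{-1}$. When $x,y$ are forward, respectively backward, asymptotic, the stable and unstable \emph{holonomies} are
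\[
H^s_{x,y}=\lim_{n\to+\infty}(F^n_y)^{-1}\circ F^n_x,\qquad
H^u_{x,y}=\lim_{n\to-\infty}(F^n_y)^{-1}\circ F^n_x,
\]
provided the limits exist. Their compositions along closed paths based at $x$ form the \emph{holonomy group} at $x$, the analogue of Brin's transitivity group \cite{Brin}.

\begin{maintheorem}\label{thm:D}
Let $\alpha>0$, $k\ge1$, $s=3k+8$, and let $x\in\Sigma$ be periodic. There is $\lambda>1$ with the following property. Let $\mathcal B$ be the space of $\alpha$-H\"older maps $F:\Sigma\to\Diff_0^s(M)$ with $\sup_y\|D(F_y^{\pm1})\|<\lambda$. Then $\mathcal B$ contains a $C^\alpha$-open set $\mathcal O$ such that:
\begin{itemize}
\item[(i)] for $F\in\mathcal O$, the $C^k$ closure of the holonomy group at $x$ contains $G$;
\item[(ii)] every $F\in\mathcal B$ is a uniform limit of elements of $\mathcal O$, and it is a $C^\alpha$ limit of them if it is H\"older with some exponent greater than $\alpha$.
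\end{itemize}
\end{maintheorem}

This has the same form as \cite[Theorem A]{NRR2}: approximation by H\"older-open sets on which the phenomenon holds everywhere. We stress that all our results concern groups, whereas those of \cite{NRR1,NRR2} concern forward products. We do not prove the analogue of Theorem \ref{thm:A} for semigroups.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects notation and standard estimates. Section \ref{sec:source} constructs the vector fields attached to a dominant source. Section \ref{sec:small} defines the test sets and produces small group elements that approach these fields. Section \ref{sec:test} proves Theorem \ref{thm:B}, and Section \ref{sec:main} proves Theorems \ref{thm:C}, \ref{thm:A} and \ref{thm:D}. Section \ref{sec:questions} lists some questions.

\section{Preliminaries and Notations}\label{sec:prelim}

We identify an open subset of $M$ with the ball $B_4\subset\R^d$, where $B_r$ denotes the open ball of radius $r$ about $0$. We fix a Riemannian metric that is Euclidean on $B_4$. Let $\fX^j$ be the space of $C^j$ vector fields, with norm $\|V\|_j=\sum_{i\le j}\sup\|\nabla^iV\|$. We write $\phi^t_V$ for the flow of $V$, and $h_*V=(Dh\cdot V)\circ h^{-1}$. In coordinates, $[A,B]=DB\cdot A-DA\cdot B$.

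A diffeomorphism $u$ that is uniformly close to the identity can be written as $u(x)=\exp_x\hat u(x)$ for a small vector field $\hat u$. We put $\|u\|_j=\|\hat u\|_j$. The letter $C$ denotes constants that may change from line to line.

\subsection{Diffeomorphisms close to the identity}

\begin{lemma}\label{lem:standard}
Let $j\ge1$ and $h\in\Diff^{j+2}(M)$. If $\|u\|_1$ and $\|u'\|_1$ are small enough, then:
\begin{itemize}
\item[(i)] $\|V\|_j\le C\|V\|_0^{2/3}\|V\|_{3j}^{1/3}$;
\item[(ii)] $\|u\circ u'\|_j+\|u^{-1}\|_j\le C(\|u\|_j+\|u'\|_j)$;
\item[(iii)] $\|h_*V\|_j\le\sup_x\big(\|Dh(x)\|\,\|Dh(x)^{-1}\|^j\big)\,\|V\|_j+C\|V\|_{j-1}$;
\item[(iv)] $\|\widehat{huh^{-1}}-h_*\hat u\|_j\le C\|u\|_0\|u\|_j$.
\end{itemize}
The constants and the required smallness depend only on $M$, $j$ and a bound for the $C^{j+2}$ norms of $h^{\pm1}$.
\end{lemma}

\begin{proof}
Items (i) and (ii) are the interpolation inequality and the tame estimates for composition and inversion \cite[Part II]{Hamilton}. Item (iii) is the chain rule, with the term containing $\nabla^jV$ singled out. For (iv), Taylor's formula gives
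\[
\exp_{h(x)}^{-1}h(\exp_x\xi)=Dh(x)\xi+Q(x,\xi)(\xi,\xi),
\]
with $Q$ of class $C^j$. Substitute $\xi=\hat u(x)$ and use the tame estimates $\|Q(\cdot,\hat u)\|_j\le C(1+\|u\|_j)$ and $\|ab\|_j\le C(\|a\|_0\|b\|_j+\|a\|_j\|b\|_0)$. Composing with $h^{-1}$ costs a further constant factor.
\end{proof}

Note that $\|u\|_j$ is allowed to be large in (ii) and (iv).

\begin{lemma}\label{lem:commutator}
Suppose that $\|A\|_2,\|B\|_2\le T$, that $0<\beta\le\eta\le1$, and that
\[
\|\hat u-\beta A\|_1\le\eta\beta,\qquad\|\hat u'-\beta B\|_1\le\eta\beta.
\]
If $\beta$ is small in terms of $T$, then $w=uu'(u'u)^{-1}$ satisfies $\|\hat w+\beta^2[A,B]\|_0\le C_T\,\eta\beta^2$.
\end{lemma}

\begin{proof}
In a chart write $u=\id+a$ and $u'=\id+a'$. Then $a-\beta A$ and $a'-\beta B$ are $O(\eta\beta)$ in $C^1$. Hence
\begin{align*}
uu'(x)-u'u(x)&=\big(a(x+a'(x))-a(x)\big)-\big(a'(x+a(x))-a'(x)\big)\\
&=-\beta^2[A,B](x)+O(\eta\beta^2).
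\end{align*}
The left side equals $w(y)-y$ for $y=u'u(x)$, and $|y-x|=O(\beta)$.
\end{proof}

\subsection{Vector fields tangent to a group}
Let $k\ge1$, let $\Gamma$ be a subgroup of $\Diff^{k+2}(M)$, and let $\overline\Gamma$ be its closure in the topological group $\Diff^k(M)$. Define
\[
\fh_k(\Gamma)=\{X\in\fX^{k+1}:\ \phi_X^t\in\overline\Gamma\text{ for all }t\in\R\}.
\]

\begin{lemma}\label{lem:tangent}
The following hold.
\begin{itemize}
\item[(i)] Let $u_i\in\overline\Gamma$ and $\beta_i\to0^+$. If the fields $\hat u_i/\beta_i$ are bounded in $\fX^{k+1}$ and converge uniformly to $X\in\fX^{k+1}$, then $X\in\fh_k(\Gamma)$.
\item[(ii)] $\fh_k(\Gamma)$ is a closed $\Gamma$-invariant linear subspace of $\fX^{k+1}$.
\item[(iii)] If $\fX^\infty\subset\fh_k(\Gamma)$, then $G\subset\overline\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $t>0$, the maps $u_i^{\lfloor t/\beta_i\rfloor}$ converge uniformly to $\phi^t_X$, by the convergence of Euler's method. They and their inverses are bounded in $C^{k+1}$, by the chain rule and Gronwall's inequality. So they converge in $C^k$.

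(ii) Closedness, invariance and stability under scalar multiples are immediate. For sums, apply (i) to $u_i=\phi_X^{1/i}\circ\phi_Y^{1/i}$ with $\beta_i=1/i$.

(iii) An element of $G$ is the time-one map of a smooth time-dependent vector field. Approximating this field by fields that are piecewise constant in time exhibits it as a $C^k$ limit of products of flows.
\end{proof}

\section{From a Dominant Source to Vector Fields}\label{sec:source}

Fix $k\ge1$ and set
\[
\ell=k+1,\qquad K=3\ell,\qquad R=K+2=3k+5,\qquad\Lambda=2\cdot3^{50},\qquad\rho=\frac1{10\Lambda}.
\]
Choose $\mu>1$ with $\mu^{K+1}<3/2$.

Let $g_0\in G$ be the identity outside $B_3$, and let $g_0(x)=\varphi(|x|)\,x/|x|$ on $B_3$. Here $\varphi$ is smooth, $\varphi'>0$, and
\[
\varphi(r)=\Lambda r\ \text{ on }[0,2\rho],\qquad\varphi(r)>r\ \text{ on }(0,1],\qquad\varphi(2)<2.
\]
On $[1,3]$ we take $\varphi$ so $C^1$-close to the identity that $\|Dg_0(x)^{\pm1}\|<\mu$ for $x\notin B_1$.

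There is an integer $n_0$ such that every $g\in\Diff^R(M)$ sufficiently $C^1$-close to $g_0$ has the following properties.
\begin{itemize}
\item[(S1)] It has a fixed point $p\in B_{\rho/2}$, depending continuously on $g$. For $x\in B_\rho$,
\[
\|Dg(x)\|\le\mu\Lambda,\qquad\|Dg(x)^{-1}\|\le\frac\mu\Lambda,\qquad\frac\Lambda\mu|x-p|\le|g(x)-p|\le\mu\Lambda|x-p|.
\]
\item[(S2)] The sets $M\setminus B_\rho$, $M\setminus B_1$ and $\overline{B_2}$ are forward invariant, and $g^{n_0}$ maps $M\setminus B_\rho$ into $M\setminus B_1$.
\item[(S3)] $\|Dg(x)^{\pm1}\|\le\mu$ for $x\notin B_1$.
\end{itemize}
We call $p$ a \emph{dominant source} and write $L=Dg(p)$. A constant is \emph{uniform} if it can be taken the same for all $g$ in a $C^5$-neighborhood of $g_0$.

\begin{lemma}\label{lem:growth}
If $1\le j\le K$, $V\in\fX^j$ and $V(p)=0$, then
\[
\|g_*^nV\|_j\le C\,2^n\|V\|_j\qquad\text{for all }n\ge0.
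\]
The constant is uniform for $j\le3$.
\end{lemma}

\begin{proof}
A forward orbit first stays in $B_\rho$, then spends at most $n_0$ iterates in $B_1\setminus B_\rho$, and then remains outside $B_1$. Some of these parts may be empty. If the first part has at least $m$ points, then $\dist(x,p)\le(\mu/\Lambda)^m\operatorname{diam}M$ for the initial point $x$. Multiplying the bounds in (S1) and (S3) gives, with uniform constants,
\begin{equation}\label{eq:derivatives}
\begin{gathered}
\|Dg^n(x)\|\le C(\mu\Lambda)^n,\qquad\|Dg^n(x)\|\,\dist(x,p)\le C\mu^{2n},\\
\|Dg^n(x)\|\,\|Dg^n(x)^{-1}\|^j\le C\mu^{(j+1)n}\qquad(1\le j\le K).
\end{gathered}
\end{equation}
Since $|V(x)|\le\|V\|_1\dist(x,p)$, the second bound yields $\|g^n_*V\|_0\le C2^n\|V\|_1$.

Choose $n_1$ such that the third bound is at most $(3/2)^{n_1}$ for $n=n_1$. By Lemma \ref{lem:standard}(iii),
\[
\|g_*^{n+n_1}V\|_j\le(3/2)^{n_1}\|g_*^nV\|_j+C\|g^n_*V\|_{j-1}.
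\]
By induction on $j$, the last term is at most $C2^n\|V\|_j$. As $3/2<2$, iterating the inequality proves the lemma. For $j\le3$, all the constants are controlled by the $C^5$ norms of $g^{\pm1}$.
\end{proof}

The value at $p$, on the other hand, is multiplied by $L$ under $g_*$. This gap singles out a $d$-dimensional invariant space of vector fields. They are the leading resonant states of $g_*$, in the spirit of \cite{DR}.

\begin{proposition}\label{prop:fields}
There is a linear map $v\mapsto X_v$ from $\R^d$ to $\fX^K$ with the following properties.
\begin{itemize}
\item[(i)] $X_v(p)=v$, $g_*X_v=X_{Lv}$, and $X_v$ is supported in $\overline{B_2}$.
\item[(ii)] If $1\le j\le K$ and $v\mapsto Y_v\in\fX^j$ is linear with $Y_v(p)=v$, then $g^n_*Y_{L^{-n}v}\to X_v$ in $\fX^j$.
\item[(iii)] $\|X_v\|_3\le C|v|$ with a uniform constant, and $X_v\in\fX^1$ depends continuously on $g$ in the $C^5$ topology.
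\item[(iv)] There is a $C^K$ diffeomorphism $\Phi$ from $\R^d$ onto an open set containing $B_\rho$ such that $g\circ\Phi=\Phi\circ L$ and $\Phi^*X_v$ is the constant field $v$.
\item[(v)] If $g=g_0$, then $X_v=v$ on $B_\rho$ and $\langle X_v,v\rangle\ge0$ on $B_4$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\chi\ge0$ be smooth, supported in $B_{2\rho}$ and equal to $1$ on $B_\rho$. Put $X_{v,n}=g_*^n(\chi L^{-n}v)$. With $v'=L^{-n}v$,
\[
X_{v,n+1}-X_{v,n}=g^n_*\big(g_*(\chi L^{-1}v')-\chi v'\big).
\]
The field in parentheses vanishes at $p$. By Lemma \ref{lem:growth}, the difference has $C^K$ norm at most $C(2\mu/\Lambda)^n|v|$. So $X_v=\lim_nX_{v,n}$ exists in $\fX^K$, and the convergence in $\fX^3$ is uniform in $g$. This gives (iii), and (i) follows using $g(\overline{B_2})\subset\overline{B_2}$. For (ii), apply Lemma \ref{lem:growth} to $Y_{v'}-X_{v'}$.

For (iv), the first bound in \eqref{eq:derivatives} gives
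\[
\|[X_{v_1},X_{v_2}]\|_0=\big\|g_*^n[X_{L^{-n}v_1},X_{L^{-n}v_2}]\big\|_0\le C(\mu\Lambda)^n(\mu/\Lambda)^{2n}\longrightarrow0.
\]
So the fields $X_v$ commute. Put $\Phi(t)=\phi^1_{X_t}(p)$. Then $D\Phi(t)v=X_v(\Phi(t))$ and $\Phi=g^n\circ\Phi\circ L^{-n}$ for all $n$. The map $\Phi$ is a diffeomorphism near $0$ and $L^{-n}\to0$, so $\Phi$ is an injective local diffeomorphism on $\R^d$. Its image contains every point whose backward orbit tends to $p$. By (S1) and (S2), this includes $B_\rho$.

For (v), $g_0$ is the homothety of ratio $\Lambda$ on $B_\rho$, so $X_{v,n}=v$ there. Moreover $g_0^n$ is radial with increasing profile. Its derivative is therefore symmetric and positive definite, which gives $\langle X_{v,n},v\rangle\ge0$.
\end{proof}

\section{Small Elements of the Group}\label{sec:small}

\subsection{The test sets}
Besides $g$, we use auxiliary diffeomorphisms $\gamma_i$, $\kappa$ and $h_i$, finite in number, subject to three conditions.
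\begin{itemize}
\item[(T1)] For every unit vector $v$, the vectors $(\gamma_{i*}X_v)(p)$ span $\R^d$, and
\[
\max_i\big|[X_v,\gamma_{i*}X_v](p)\big|\ge1.
\]
\item[(T2)] $\kappa(\overline{B_2})\subset B_\rho$, and the linear map $v\mapsto\int_{\R^d}\Phi^*(\kappa_*X_v)\,dt$ is invertible.
\item[(T3)] The sets $h_i(B_\rho)$ cover $M$.
\end{itemize}

\begin{lemma}\label{lem:auxiliary}
There are auxiliary maps in $G$ such that \textup{(T1)--(T3)} hold for $g=g_0$, and continue to hold after $C^5$-small perturbations of $g$ and of these maps.
\end{lemma}

\begin{proof}
For $g=g_0$ we have $p=0$ and $X_v=v$ near $0$. Given a unit vector $v$, take an element of $G$ equal to $x\mapsto x+\langle x,v\rangle^2v$ near $0$. The corresponding bracket at $0$ is $2v$. Take also elements of $G$ that are linear near $0$ and send $v$ to the vectors of a basis. These choices work for all unit vectors near $v$, so finitely many $\gamma_i$ suffice by compactness. Condition (T1) persists by Proposition \ref{prop:fields}(iii).

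Let $\kappa\in G$ be a homothety of small ratio $a>0$ near $\overline{B_2}$. Let $\mathbf X(x)$ be the matrix $v\mapsto X_v(x)$. Since $D\Phi=\mathbf X\circ\Phi$, the integral in (T2) equals
\[
\int_{B_\rho}\mathbf X^{-1}(\kappa_*X_v)\,|\det\mathbf X|^{-1}\,dx,
\]
which depends continuously on $g$ and $\kappa$. For $g=g_0$ it equals $a^{d+1}\int X_v\,dx$. By Proposition \ref{prop:fields}(v), this vector has positive inner product with $v\ne0$. Thus (T2) holds and persists.

Finally, $G$ acts transitively on the compact manifold $M$. So finitely many images of $B_{\rho/2}$ cover $M$, and (T3) holds and persists.
\end{proof}

From now on all these maps belong to $\Diff^R(M)$. Uniform constants are also required to be the same over $C^5$-neighborhoods of the auxiliary maps.

For $u$ close to the identity, split $\hat u$ into its leading part and a remainder:
\[
\hat u=X_{\hat u(p)}+W(u),\qquad b(u)=|\hat u(p)|.
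\]
The remainder $W(u)$ vanishes at $p$. For $1\le j\le K$ put
\[
e_j(u)=\sup_{n\ge0}2^{-n}\|g_*^nW(u)\|_j.
\]
By Lemma \ref{lem:growth} and Proposition \ref{prop:fields}, with uniform constants for $j\le3$,
\begin{equation}\label{eq:norms}
\|W(u)\|_j\le e_j(u)\le C\|u\|_j,\qquad\|u\|_j\le C\big(b(u)+e_j(u)\big).
\end{equation}
We keep track of higher derivatives through
\[
A_j(u)=b(u)^{1/10}\,\|u\|_{3j}\qquad(j=1\text{ or }\ell).
\]

\begin{definition}\label{def:seed}
Given $\eta,\beta_*>0$, a diffeomorphism $u\in\Diff^R(M)$ is a \emph{seed} if
\[
0<b(u)<\beta_*,\qquad\|W(u)\|_1<\eta\,b(u),\qquad A_1(u)<1.
\]
\end{definition}

\subsection{From a seed to a smaller seed}

\begin{proposition}\label{prop:step}
There are uniform $\eta,\beta_*\in(0,1)$ with the following property. For every seed $u$, with $\beta=b(u)$, the group generated by $u$, $g$ and the $\gamma_i$ contains a seed $u^+$ with $b(u^+)\le\beta^{5/4}$. Moreover,
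\begin{equation}\label{eq:step}
A_j(u^+)\le C\beta^{1/200}A_j(u),\qquad\frac{e_j(u^+)}{b(u^+)}\le C\beta^{3/100}\big(1+A_j(u)\big).
\end{equation}
For $j=1$ this holds with a uniform $C$. For $j=\ell$ it holds when $\beta$ is small enough, where this threshold and $C$ may depend on $g$ and the $\gamma_i$, but not on $u$.
\end{proposition}

\begin{proof}
We take $\beta_*\le\eta$. Every estimate below that involves only norms of order at most $3$ is uniform.

\smallskip
\noindent\emph{The commutator.}
Let $v=\hat u(p)/\beta$, and choose $\gamma$ among the $\gamma_i$ with $|[X_v,\gamma_*X_v](p)|\ge1$. Put $u'=\gamma u\gamma^{-1}$ and $w=uu'(u'u)^{-1}$. By Lemma \ref{lem:standard},
\[
\|\hat u'-\beta\gamma_*X_v\|_1\le C\eta\beta.
\]
Lemma \ref{lem:commutator} then gives $\|\hat w+\beta^2[X_v,\gamma_*X_v]\|_0\le C\eta\beta^2$. Fix $\eta$ so small that this is at most $\beta^2/2$. Together with Lemma \ref{lem:standard}, we obtain
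\begin{equation}\label{eq:w}
b(w)\ge\beta^2/2,\qquad\|w\|_0\le C\beta^2,\qquad\|w\|_{3j}\le C\|u\|_{3j}=C\beta^{-1/10}A_j(u).
\end{equation}
Since $\frac43-\frac1{30}=\frac{13}{10}$, interpolation yields
\begin{equation}\label{eq:w-middle}
\|w\|_j\le C\beta^{13/10}A_j(u)^{1/3}.
\end{equation}

\smallskip
\noindent\emph{The conjugations.}
Let $w_n=g^nwg^{-n}$, and suppose that $\|w_n\|_1\le\beta$. Since $w_{n+1}(p)=g(w_n(p))$, property (S1) gives
\begin{equation}\label{eq:b-growth}
3^{50}\,b(w_n)\le b(w_{n+1})\le2\Lambda\,b(w_n).
\end{equation}
Let $1\le i\le K$. By Lemma \ref{lem:standard}(iv), $\hat w_{n+1}=g_*\hat w_n+E$ with $\|E\|_i\le C\beta\|w_n\|_i$. By Proposition \ref{prop:fields}(i),
\[
W(w_{n+1})=g_*W(w_n)+E-X_{E(p)}.
\]
Hence, as soon as $C\beta\le1$,
\[
e_i(w_{n+1})\le2e_i(w_n)+C\beta\big(b(w_n)+e_i(w_n)\big)\le3e_i(w_n)+C\beta\,b(w_n).
\]
We sum these inequalities using \eqref{eq:b-growth}. If $\|w_m\|_1\le\beta$ for all $m<n$, then
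\begin{equation}\label{eq:e-growth}
e_i(w_n)\le3^ne_i(w)+C\beta\,b(w_n).
\end{equation}

Suppose that moreover $b(w_n)\le\beta^{5/4}$. Then \eqref{eq:w} and \eqref{eq:b-growth} give $3^{50n}\le2\beta^{-3/4}\le\beta^{-1}$, that is,
\begin{equation}\label{eq:cost}
3^n\le\beta^{-1/50}.
\end{equation}
Use \eqref{eq:norms}, \eqref{eq:w-middle} and \eqref{eq:e-growth} with $i=j=1$, and recall that $A_1(u)<1$. For $\beta_*$ small we get
\[
\|w_n\|_1\le C\big(\beta^{5/4}+\beta^{13/10-1/50}\big)\le\beta.
\]
By induction, the hypothesis $\|w_n\|_1\le\beta$ thus holds for as long as $b(w_n)$ has not exceeded $\beta^{5/4}$.

\smallskip
\noindent\emph{The new seed.}
Let $n$ be the first integer with $b(w_n)>\beta^{5/4}/(2\Lambda)$, and put $u^+=w_n$. By \eqref{eq:w} and \eqref{eq:b-growth}, this integer exists and $b(u^+)\le\beta^{5/4}$. Combining \eqref{eq:norms} and \eqref{eq:w}--\eqref{eq:cost}, with $i=3j$ and with $i=j$, gives
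\[
\|u^+\|_{3j}\le C\beta^{-1/50}\|u\|_{3j},\qquad e_j(u^+)\le C\beta^{13/10-1/50}A_j(u)^{1/3}+C\beta\,b(u^+).
\]
In the first bound we used $b(u^+)\le\beta\le\|u\|_{3j}$. Now \eqref{eq:step} follows from
\[
\tfrac18-\tfrac1{50}-\tfrac1{10}=\tfrac1{200},\qquad\tfrac{13}{10}-\tfrac1{50}-\tfrac54=\tfrac3{100}.
\]
The case $j=1$ of \eqref{eq:step} shows that $u^+$ is a seed if $\beta_*$ is small.
\end{proof}

\begin{corollary}\label{cor:flow}
If a subgroup $\Gamma$ of $\Diff^R(M)$ contains $g$, the $\gamma_i$ and a seed, then $X_v\in\fh_k(\Gamma)$ for some unit vector $v$.
\end{corollary}

\begin{proof}
Let $u_0\in\Gamma$ be a seed and put $u_{m+1}=u_m^+$. Then $b(u_m)\to0$, so \eqref{eq:step} eventually applies with $j=\ell$. Its first inequality shows that $A_\ell(u_m)$ is bounded. Its second inequality then gives $\|W(u_m)\|_\ell/b(u_m)\to0$. Along a subsequence, $\hat u_m(p)/b(u_m)$ tends to a unit vector $v$, and so $\hat u_m/b(u_m)\to X_v$ in $\fX^\ell$. Apply Lemma \ref{lem:tangent}(i).
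\end{proof}

\section{The Finite Test Principle}\label{sec:test}

We first prove a version in finite regularity. Its test sets depend on $k$, but they are always open in the same topology.

\begin{theorem}\label{thm:finite}
For every $k\ge1$ there are finitely many $C^5$-open subsets of $\Diff^{3k+5}(M)$, each meeting $G$, with the following property. If a subgroup $\Gamma$ of $\Diff^{3k+5}(M)$ meets all of them, then its $C^k$ closure contains $G$.
\end{theorem}

\begin{proof}
Fix $\eta$ and $\beta_*$ as in Proposition \ref{prop:step}. For $g=g_0$ there is a seed $u_0\in G$. Indeed, take $\hat u_0=tZ$, where $Z$ is a smooth field $C^1$-close to some $X_v\ne0$ and $t>0$ is small. By Proposition \ref{prop:fields}(iii), being a seed is a $C^5$-open condition on the pair $(g,u)$. The test sets are small $C^5$-neighborhoods of $g_0$, of $u_0$ and of the maps in Lemma \ref{lem:auxiliary}. Let $\Gamma$ meet all of them, choose $g,\gamma_i,\kappa,h_i$ and a seed in $\Gamma$ accordingly, and write $\fh=\fh_k(\Gamma)$.

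\smallskip
\noindent\emph{Step 1: $\fh$ contains every $X_v$.}
By Corollary \ref{cor:flow}, $\fh$ contains some $X_{v_0}\ne0$, and hence the fields $\gamma_{i*}X_{v_0}$. By (T1), there is a linear map $v\mapsto Y_v\in\fh$ with $Y_v(p)=v$. Since $\fh$ is closed and $g$-invariant, Proposition \ref{prop:fields}(ii) gives $X_v\in\fh$ for all $v$.

\smallskip
\noindent\emph{Step 2: $\fh$ contains every $C^\ell$ field compactly supported in $B_\rho$.}
Let $\mathfrak k$ be the space of compactly supported $C^\ell$ fields $Z$ on $\R^d$ with $\Phi_*Z\in\fh$. It is closed under $C^\ell$ limits with supports in a fixed compact set. By Proposition \ref{prop:fields}(iv), it is invariant under $L_*^{\pm1}$. It is also invariant under translations, because these correspond to the maps $\phi^1_{X_v}\in\overline\Gamma$. Using Riemann sums, we see that it is invariant under convolution with any $\psi\in C_c^\infty(\R^d)$.

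The fields $\kappa_*X_v$ are supported in $\kappa(\overline{B_2})\subset B_\rho$, so their pullbacks by $\Phi$ lie in $\mathfrak k$. By (T2), there is a linear map $v\mapsto Z_v\in\mathfrak k$ with $\int Z_v=v$. Put
\[
Z_{v,n}(t)=|\det L|^n\,L^{-n}Z_{L^nv}(L^nt).
\]
These fields belong to $\mathfrak k$, their supports shrink to $0$, and
\[
\int Z_{v,n}=v,\qquad\int|t|\,|Z_{v,n}(t)|\,dt\le C\|L^{-n}\|^2\|L^n\|\le C(\mu^3/\Lambda)^n.
\]
It follows that $\|\psi*Z_{v,n}-\psi v\|_\ell\le C\|\psi\|_{\ell+1}(\mu^3/\Lambda)^n\to0$. Hence $\psi v\in\mathfrak k$ for all $\psi$ and $v$. So $\mathfrak k$ contains all compactly supported smooth fields and, by approximation, all compactly supported $C^\ell$ fields.

\smallskip
\noindent\emph{Step 3: conclusion.}
By invariance, $\fh$ contains every $C^\ell$ field compactly supported in some $h_i(B_\rho)$. By (T3) and a partition of unity, $\fh=\fX^\ell$. Lemma \ref{lem:tangent}(iii) finishes the proof.
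\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal U_1,\dots,\mathcal U_q$ be the intersections with $G$ of the test sets of Theorem \ref{thm:finite} for $k=5$. A dense subgroup meets all of them.

Conversely, a subgroup $\Gamma\subset G$ that meets all of them is $C^5$-dense in $G$. For any $k$, the test sets of Theorem \ref{thm:finite} are $C^5$-open and meet $G$, so $\Gamma$ meets these too. Thus $\Gamma$ is $C^k$-dense for every $k$, which means that it is dense in $G$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A}, \ref{thm:C} and \ref{thm:D}}\label{sec:main}

\subsection{Pairs of vector fields}
The next lemma rests on the familiar fact that brackets of rapidly oscillating fields have non-trivial averages; compare \cite{KJ}.

\begin{lemma}\label{lem:generic}
Fix $X\in\fX^\infty$. For $Y$ in a residual subset of $\fX^\infty$, the closure of the Lie algebra generated by $X$ and $Y$ contains every smooth field compactly supported in $\{X\ne0\}$.
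\end{lemma}

\begin{proof}
Consider a flow box in which $X=\partial_1$. Let $P$ be a smooth field compactly supported in it, with first component $P^1$. For $j\ge1$, let $\mathcal G(P,j)$ be the set of $Y$ for which some Lie polynomial in $X,Y$ is at $C^j$ distance less than $1/j$ from $P^1P$. This set is open. We show that it is dense.

Fix $Y$ and $r\ge1$. As $\omega\to\infty$, the fields
\[
Y_\omega=Y+\omega^{-r-1}\cos(\omega x_1)P
\]
tend to $Y$ in $C^r$. Let $\mathcal D=[X,\cdot\,]$, which acts as $\partial_1$ in the box. Let $m>r+j+1$ be a multiple of $4$. Then
\[
V:=\omega^{r+1-m}\mathcal D^mY_\omega=V_0+\omega^{r+1-m}\mathcal D^mY,\qquad V_0=\operatorname{Re}\big(e^{i\omega x_1}P_\omega\big),
\]
where $P_\omega=(1+(i\omega)^{-1}\partial_1)^mP\to P$ in $C^\infty$. Expanding the bracket, we find
\[
\omega^{-2}[\mathcal DV_0,V_0]=Q_\omega+\operatorname{Re}\big(e^{2i\omega x_1}S_\omega\big),
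\]
where $Q_\omega$ and $S_\omega$ are polynomials in $1/\omega$ whose coefficients are smooth fields supported in the box. The term of order zero in $1/\omega$ is $(\sin^2\omega x_1+\cos^2\omega x_1)P^1P$. Thus $Q_\omega\to P^1P$ in $C^\infty$.

To remove the oscillating part, use $\mathcal T=1+\mathcal D^2/(4\omega^2)$. We have
\[
\mathcal T\big(e^{2i\omega x_1}S\big)=\omega^{-1}e^{2i\omega x_1}\Big(i\,\partial_1S+\frac{\partial_1^2S}{4\omega}\Big).
\]
So $\mathcal T^{j+1}(e^{2i\omega x_1}S_\omega)$ is $O(1/\omega)$ in $C^j$, while $\mathcal T^{j+1}Q_\omega\to P^1P$. For every $n\ge0$, the difference $\omega^{-2}([\mathcal DV,V]-[\mathcal DV_0,V_0])$ is $O(\omega^{r+1-m+n})$ in $C^n$, and $\mathcal T$ preserves such bounds. Therefore
\[
\omega^{-2}\,\mathcal T^{j+1}[\mathcal DV,V]\longrightarrow P^1P\qquad\text{in }C^j.
\]
The left side is a Lie polynomial in $X$ and $Y_\omega$. Hence $Y_\omega\in\mathcal G(P,j)$ for large $\omega$, and $\mathcal G(P,j)$ is dense.

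Cover $\{X\ne0\}$ by countably many flow boxes, and take a countable dense set of fields $P$ in each. Let $Y$ belong to all the corresponding sets $\mathcal G(P,j)$. The closed Lie algebra generated by $X,Y$ then contains $P^1P$ for every $P$ compactly supported in one of the boxes. By polarization it contains $P^1Q+Q^1P$. Taking $P=\partial_1$ on the support of $Q$ gives $Q+Q^1\partial_1$, and every field compactly supported in the box has this form. Conclude with a partition of unity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $X$ have finitely many zeros. Let $Y$ satisfy the conclusion of Lemma \ref{lem:generic} and be non-zero at those points. Such pairs are dense. Let $\Gamma$ be the group generated by the two flows, and let $\fh=\fX^\infty\cap\fh_5(\Gamma)$.

The space $\fh$ is closed in $\fX^\infty$ and invariant under the flows of its elements. Differentiating, we see that it is a Lie algebra. So it contains all fields compactly supported in $\{X\ne0\}$. The flow of $Y$ moves each zero of $X$ into this set, so $\fh$ also contains the fields supported near the zeros. Thus $\fh=\fX^\infty$. By Lemma \ref{lem:tangent}(iii), $\Gamma$ is $C^5$-dense, and by Theorem \ref{thm:B} it is dense.

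Now let $(X,Y)$ be any pair whose flows generate a dense subgroup. Each $\mathcal U_i$ contains a product $\phi_X^{s_1}\phi_Y^{t_1}\cdots\phi_X^{s_n}\phi_Y^{t_n}$. These finitely many products remain in the sets $\mathcal U_i$ under $C^5$-small changes of $X$ and $Y$. They also remain there when the $s_j$ and the $t_j$ are replaced by the nearest integer multiples of sufficiently small $s\ne0$ and $t\ne0$. Theorem \ref{thm:B} now gives both the openness and the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If a tuple generates a dense subgroup, then each $\mathcal U_i$ contains a word in its entries. Words depend continuously on the tuple in the $C^5$ topology. By Theorem \ref{thm:B}, all $C^5$-close tuples in $G^N$ generate dense subgroups. Theorem \ref{thm:C} provides pairs arbitrarily close to $(\id,\id)$ that generate dense subgroups, and we may complete them by copies of the identity.
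\end{proof}

\subsection{H\"older cocycles}
We embed $M$ in a Euclidean space, so that $\Diff^s_0(M)$ lies in a Banach space of $C^s$ maps. H\"older norms of cocycles refer to this space. Recall that $R=3k+5$ and $s=R+3$. The following construction is standard; compare \cite{BK}.

\begin{lemma}\label{lem:holonomy}
If $\lambda>1$ is close enough to $1$, then the holonomies of every $F\in\mathcal B$ exist in $\Diff^R(M)$. For fixed endpoints they depend continuously on $F$.
\end{lemma}

\begin{proof}
Let $y,z$ be forward asymptotic and put $H_n=(F^n_z)^{-1}\circ F^n_y$. Then
\[
H_{n+1}=H_n\circ\theta_n,\qquad\theta_n=(F^n_y)^{-1}\circ u_n\circ F^n_y,\qquad u_n=F_{\sigma^nz}^{-1}\circ F_{\sigma^ny}.
\]
For large $n$ we have $\|u_n\|_{R+1}\le C2^{-\alpha n}$. By the chain rule, the $C^s$ norms of $(F^n_y)^{\pm1}$ are at most $C\lambda^{(s+1)n}$. Another use of the chain rule gives
\[
\|\theta_n\|_{R+1}\le C\lambda^{cn}2^{-\alpha n},
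\]
with $c$ depending only on $k$. Choose $\lambda$ with $\lambda^c<2^\alpha$. Then the maps $H_n^{\pm1}$ are bounded in $C^{R+1}$ and converge uniformly, so they converge in $C^R$. The estimates are locally uniform in $F$, which gives continuity. The unstable case is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\mathcal O$ be the set of $F\in\mathcal B$ whose holonomy group at $x$ meets all the test sets of Theorem \ref{thm:finite}. It is open by Lemma \ref{lem:holonomy}, and it satisfies (i).

Given $F\in\mathcal B$, replace it on each cylinder with coordinates in $[-n,n]$ by one of its values there. The resulting locally constant cocycles lie in $\mathcal B$ and converge uniformly to $F$. If $F$ is $\alpha'$-H\"older with $\alpha'>\alpha$, their $C^\alpha$ distance to $F$ is $O(2^{-(\alpha'-\alpha)n})$. For (ii), it therefore suffices to approximate in $C^\alpha$ a cocycle $F\in\mathcal B$ that depends only on the coordinates in some $[-m,m]$. As in the linear theory \cite{BGV}, we perturb along homoclinic orbits.

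Since $\Sigma$ is transitive and has positive entropy, some point differs from $x$ on a non-empty finite set of coordinates. Shift it by multiples of the period of $x$. We get a point $y^-$ that differs from $x$ only to the left of $-m$, and two distinct points $y_1^+,y_2^+$ that differ from $x$ only to the right of $m$. Let $z_i$ have the past of $y^-$ and the future of $y_i^+$. In the loop
\begin{equation}\label{eq:loop}
H^u_{y_i^+,\,x}\circ H^s_{z_i,\,y_i^+}\circ H^u_{y^-,\,z_i}\circ H^s_{x,\,y^-}
\end{equation}
all four holonomies of $F$ are the identity.

The points $z_1$, $z_2$ and $y^-$ lie on distinct orbits, because the sets where they differ from $x$ have distinct diameters. These orbits accumulate only on the orbit of $x$. So there are disjoint clopen neighborhoods $U_i$ of $z_i$ that meet the orbits of $x,y^-,z_1,z_2$ only at $z_i$.

Given $f_1,f_2\in G$, replace $F_y$ by $F_y\circ f_i$ for $y\in U_i$. This perturbation tends to zero in $C^\alpha$ as $f_1,f_2\to\id$. It turns $H^s_{z_i,y_i^+}$ into $f_i$ and does not affect the other factors of \eqref{eq:loop}. Hence the new holonomy group contains $f_1$ and $f_2$. By Theorem \ref{thm:A}, we can choose them arbitrarily close to the identity and generating a dense subgroup of $G$. The perturbed cocycle then belongs to $\mathcal O$.
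\end{proof}

\section{Further Comments and Questions}\label{sec:questions}

\subsection{Semigroups and regularity}
Inverses enter our proof twice, in the commutators and in the conjugations. The covering condition of \cite{NRR1,NRR2} does without them, and it needs only H\"older control. We made no attempt to optimize the exponent $5$.

\begin{question}
Is there a non-empty open set of tuples, each of which generates a dense subsemigroup of $G$? Does Theorem \ref{thm:B} hold with $C^{1+\alpha}$-open test sets?
\end{question}

\subsection{Tuples close to the identity}
Theorem \ref{thm:C} gives stable density near the identity along an open and dense set of directions. In a semisimple Lie group, the pairs that generate a dense subgroup are dense in a whole neighborhood of the identity \cite{BG}.

\begin{question}
Is the open set of Theorem \ref{thm:A} dense in a neighborhood of $(\id,\dots,\id)$?
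\end{question}

\subsection{Conservative diffeomorphisms}
A dominant source cannot preserve a volume form, so the conservative case calls for a different mechanism.

\begin{question}
Does the finite test principle hold for the group of Hamiltonian diffeomorphisms of a closed symplectic manifold, for instance for the two-sphere?
\end{question}

\end{document}
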